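# A ZERO–ONE PRINCIPLE FOR RANDOM WALKS ON SYMMETRIC GROUPS AND WREATH PRODUCTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, apart from parity, the relaxation time of *every* shuffle of $n$ distinct cards is at most a fixed power of $\log n$ times the relaxation time of the same shuffle applied to a deck of red and black cards. No assumption is made on the support, the weights, or the symmetries of the shuffle. For an abelian group $G$ with $n>2|G|$, we deduce that the relaxation time of every random walk on $G\wr S_n$ is determined, to the same accuracy, by two observations: the colors of the cards, and their orientations together with the parity.

## 1. Introduction.

Suppose that a way of shuffling $n$ cards quickly erases any pattern in the arrangement of red and black. Must it quickly erase every other pattern as well? If the cards may also be turned over, or are replaced by wheels that may be spun, is it enough to watch the colors and, separately, the orientations?

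Diaconis and Shahshahani (1981) analyzed random transpositions on $S_n$, and Schoolfield (2002) analyzed two analogous walks on $G\wr S_n$. Such walks serve as benchmarks for the comparison technique of Diaconis and Saloff-Coste (1993), which changes the walk and keeps the state space. We prove a comparison of the opposite kind, which keeps the walk and changes the state space. Forgetting everything about a card except its color can only decrease the relaxation time, that is, the reciprocal of the spectral gap. Our main result is that, parity aside, it never does so by more than a fixed power of $\log n$. We call this a zero–one principle, after the principle that a comparator network sorts all inputs once it sorts all binary ones.

The earlier results of this kind known to us concern special families of walks. For walks generated by transpositions, Caputo, Liggett and Richthammer (2010) proved Aldous' conjecture that one card determines the gap. Extensions to wreath products were obtained by Cesi (2020), Levhari and Puder (2026), and Zhu (2026). Parzanchevski and Puder (2020) treated conjugation-invariant walks, and Assaf, Diaconis and Soundararajan (2011) studied riffle shuffles of colored decks. For arbitrary generators there are diameter bounds: the quasipolynomial bound of Helfgott and Seress (2014), and the recent polynomial bound of Bucić, He and Kučerák, quoted as Theorem A.17 of arXiv:2612.21244. A comparison based on the diameter loses at least a power of $n$.

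A conjecture of Kozma and Puder, recorded by Parzanchevski and Puder (2020), asserts that boundedly many cards and the parity determine the gap of every walk up to a constant factor. We do not prove this conjecture. Our theorem shows that, up to a power of $\log n$, it need only be checked for partitions with two rows.

The case of zero gap is classical. Beaumont and Peterson (1955) showed that a group of degree $n\geq10$ that is transitive on the subsets of each size contains $A_n$; see also Livingstone and Wagner (1965). Our theorem is a quantitative form of this statement. Its proof does not use the classification of finite simple groups or any diameter bound.

Section 2 collects the tools. Section 3 proves the zero–one principle for $S_n$, and Section 4 carries it over to wreath products.

## 2. Representations, Spectral Gaps, and Tuples of Cards.

### 2.1. Introduction.

Let $P$ be any probability measure on $S_n$, and let $s$ denote a random element with distribution $P$. For a vector $v$ in an orthogonal representation of $S_n$, the *Dirichlet form* is
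$$\mathcal E(v):=\tfrac12\,\mathbb E\|sv-v\|^2 .$$
It is additive over invariant orthogonal decompositions.

For a partition $\lambda$ of $n$, let $d_\lambda$ be the dimension of the irreducible representation $[\lambda]$, and let $\gamma(\lambda)$ be the minimum of $\mathcal E$ on its unit sphere. The *depth* of $\lambda$ is $n-\lambda_1$. Define
$$\gamma:=\min_{d_\lambda>1}\gamma(\lambda),\qquad \gamma_{\rm rb}:=\min_{1\le j\le n/2}\gamma([n-j,j]),\qquad \gamma_x:=\min_{1\le n-\lambda_1\le x}\gamma(\lambda).$$
The spectral gap of the walk on $S_n$ is $\min\{\gamma,\,2P(S_n\setminus A_n)\}$. If $P$ is supported on $A_n$, the gap on $A_n$ is $\gamma$. By the next section, $\gamma_{\rm rb}$ is the gap for a deck with $\lfloor n/2\rfloor$ red cards and the rest black, and $\gamma_k$ is the gap for the positions of $k$ given cards. When $P$ is not symmetric, these are the gaps of its additive symmetrization.

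Throughout, $c$ and $C$ are positive universal constants that may change from line to line, and $n$ exceeds a universal constant. Logarithms are natural, and matrices carry the Hilbert–Schmidt norm.

### 2.2. Representation Theory.

Let $X_K$ be the set of injections $I:\{1,\dots,K\}\to\{1,\dots,n\}$, regarded as $K$-tuples and given the uniform distribution. The group $S_n$ acts on the left and $S_K$ acts on the right.

Parts (a) and (b) of the following are consequences of the branching rule; see James and Kerber (1981). Part (c) is Frobenius' formula; see Ingram (1950).

**Lemma 2.2.1.**

(a) *A partition of depth $k$ occurs in $L^2(X_K)$ if and only if $k\le K$. If $k\le K\le n-k$, its multiplicity is at least $\binom Kk$.*

(b) *The constituents of the tensor product of representations of depths $k$ and $k'$ have depth at most $k+k'$.*

(c) *The average of the 3-cycles of $S_N$ acts on $[\nu]$ as the scalar*
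$$\frac{3}{N(N-1)(N-2)}\Big(\sum_{(i,j)\in\nu}(j-i)^2-\binom N2\Big).$$

Call two $r$-subsets *adjacent* if they share $r-1$ elements, and let $\mathbf B_r$ be the operator that averages over adjacent sets. The following is from Diaconis and Shahshahani (1987).

**Lemma 2.2.2.** *The functions on the $r$-subsets of an $N$-set decompose as $\bigoplus_{j=0}^{\min(r,N-r)}[N-j,j]$. On the $j$th summand, $1-\mathbf B_r$ is the scalar $j(N-j+1)/(r(N-r))$.*

### 2.3. Dirichlet Forms.

For a function $F$ from $X_K$ to a Euclidean space, we have $\mathcal E(F)=\frac12\mathbb E\|F(sI)-F(I)\|^2$ and
$$\gamma_K\,\mathbb E\|F-\mathbb EF\|^2\le\mathcal E(F).\tag{2.3.1}$$
If $F(I)$ depends only on the set underlying $I$, then $\gamma_K$ may be replaced by $\gamma_{\rm rb}$. Composing $F$ with an $L$-Lipschitz map multiplies $\mathcal E$ by at most $L^2$.

The first inequality below is due to Araki and Yamagami (1981). The second follows by computing matrix entries between eigenbases of $A$ and $B$.

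**Lemma 2.3.2.** *For matrices $A,B$ of the same shape, $\|\sqrt{AA^*}-\sqrt{BB^*}\|^2\le2\|A-B\|^2$. If $A,B$ are self-adjoint and $\varphi$ is $L$-Lipschitz, then $\|\varphi(A)-\varphi(B)\|\le L\|A-B\|$.*

A function $\xi$ from $X_K$ to an orthogonal representation of $S_K$ is *equivariant* if $\xi(I\pi)=\pi^{-1}\xi(I)$ for all $\pi\in S_K$. Let $\gamma(K,D)$ be the infimum of $\mathcal E(\xi)/\mathbb E\|\xi\|^2$ over nonzero equivariant functions with values in an irreducible representation of dimension at least $D$. If $D>1$, such functions have mean zero, so $\gamma_K\le\gamma(K,D)$.

Suppose that an equivariant $\xi$ has mean square at least $a$ on the constituents of dimension at least $D$. Splitting $\xi$ into irreducible pieces gives
$$\gamma(K,D)\le\mathcal E(\xi)/a.\tag{2.3.3}$$

**Lemma 2.3.4.** *Let $f$ be a real function on $X_K$ with $\mathbb Ef^2=1$. Put $u(I):=\big(f(I\pi)/\sqrt{K!}\big)_{\pi\in S_K}$ and $r:=\|u\|$. Then $u$ is equivariant, $\mathcal E(u)=\mathcal E(f)$, and*
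$$\gamma_{\rm rb}\,\mathbb E(r-1)^2\le2\mathcal E(f).$$

*Proof.* The first two assertions are immediate. The function $r$ depends only on the underlying set, $\mathbb Er^2=1$, and $\mathcal E(r)\le\mathcal E(f)$. Finally, $\mathbb E(r-1)^2=2(1-\mathbb Er)\le2\operatorname{Var}(r)$. ∎

### 2.4. Averages over Subsets.

**Lemma 2.4.1.** *Let $1\le t\le(1-\delta)r$ and $r\le(1-\delta)N$, where $\delta>0$. Let $\phi$ be a function on the $t$-subsets of an $N$-set with $|\phi|\le1$, and let $\bar\phi(R)$ be its average over the $t$-subsets of $R$.*

(a) *For a uniform adjacent pair $R,R'$ of $r$-sets, $\mathbb E(\bar\phi(R)-\bar\phi(R'))^2\le1/(\delta^2r)$.*

(b) *For every $r$-set $R$, $\sum_{x\in R}(\bar\phi(R\setminus\{x\})-\bar\phi(R))^2\le1/\delta^2$.*

*Proof.* (a) The averaging operator $U$ from $q$-sets to $(q+1)$-sets satisfies $U^*U=(1+q\mathbf B_q)/(q+1)$. By Lemma 2.2.2, this is at most $1-j/r$ on the $j$th summand when $q<r$. Passing from $\phi$ to $\bar\phi$ therefore multiplies the squared norm of the $j$th component by at most $e^{-\delta j}$. On that component, $1-\mathbf B_r\le j/(\delta r)$. Hence the left side of (a) is at most $2\max_jje^{-\delta j}/(\delta r)\le1/(\delta^2r)$.

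(b) Let $T$ be a uniform $t$-subset of $R$. The covariance matrix of the indicators $1\{x\notin T\}$ has operator norm at most $1$. Thus $\sum_x\operatorname{Cov}(\phi(T),1\{x\notin T\})^2\le1$. Divide by $\mathbb P\{x\notin T\}^2\ge\delta^2$. ∎

## 3. Random Walks on the Symmetric Group.

### 3.1. Introduction.

The following is our main result.

**Theorem 3.1.1.** *There are universal constants $a$ and $n_0$ such that, for every $n\ge n_0$ and every probability measure $P$ on $S_n$,*
$$\frac{\gamma_{\rm rb}}{(\log n)^a}\ \le\ \gamma\ \le\ \gamma_{\rm rb}.$$

The upper bound is immediate, and for the lower bound we may assume $\gamma_{\rm rb}>0$. The proof gives $a=328$, which we have not tried to optimize. The exponent is much smaller when the depth is at most
$$k_0:=\lfloor n/(\log n)^4\rfloor .$$

**Proposition 3.1.2.** *We have $\gamma_{k_0}\ge c\,\gamma_{\rm rb}/(\log n)^7$.*

In Section 3.2 we turn a slowly decaying eigenfunction into a random label of a tuple, which is informative about the tuple and is nearly preserved by the shuffle. In Section 3.3 we use such labels to color the deck, proving Proposition 3.1.2. Sections 3.4 and 3.5 show how to lower the depth of a slow eigenfunction when it exceeds $k_0$. Section 3.6 assembles these results.

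### 3.2. Labels.

In this section and the next, fix $\lambda$ of depth $k$ with $1\le k\le k_0$, and fix $\varepsilon>\gamma(\lambda)$. Put $K:=1000k$ and $N:=\binom Kk\ge1000^k$.

That many slow eigenvalues force a slow function concentrated on a small set is an observation of Arora, Barak and Steurer (2015). We need the following form.

**Lemma 3.2.1.** *There is $f\ge0$ on $X_K$ with $\mathbb Ef^2=1$, $\mathbb Ef\le N^{-1/4}$, and $\mathcal E(f)\le C\varepsilon\log n$.*

*Proof.* Let $\Delta$ be the symmetric operator on $L^2(X_K)$ associated with $\mathcal E$. Then $e^{-t\Delta}$ is a Markov matrix. Put $t_0:=(\log N)/(4\varepsilon)$. By Lemma 2.2.1(a),
$$\operatorname{tr}e^{-2t_0\Delta}\ge Ne^{-2\varepsilon t_0}=\sqrt N .$$
So there is a starting point $I_0$ for which $h_t:=|X_K|\,e^{-t\Delta}(I_0,\cdot)$ satisfies $\mathbb Eh_{t_0}^2\ge\sqrt N$.

Let $f$ be $h_{t_0}$ normalized in $L^2$. Since $\mathbb Eh_t=1$, we have $\mathbb Ef\le N^{-1/4}$. The function $\psi(t):=\log\mathbb Eh_t^2$ is convex and nonnegative, and $\psi(0)\le K\log n$. Hence
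$$2\mathcal E(f)=-\psi'(t_0)\le\frac{K\log n}{t_0}\le C\varepsilon\log n.\qquad∎$$

Write $\beta:=\mathcal E(f)$. Our aim is to show $\gamma_{\rm rb}\le C\beta(\log n)^6$, so we may assume $\beta\le\gamma_{\rm rb}/100$.

With $u$ and $r$ as in Lemma 2.3.4, put
$$\xi(I):=\frac{(u(I),1)}{\sqrt{1+r(I)^2}} .$$
This is a nonnegative unit vector with coordinates indexed by $S_K\cup\{*\}$. Radial projection onto the unit ball is 1-Lipschitz, so $\mathcal E(\xi)\le\beta$. Let $I$ be uniform, and give it a *label* $Y$ with $\mathbb P\{Y=y\mid I\}=\xi(I,y)^2$.

**Lemma 3.2.2.** *The mutual information of $I$ and $Y$ is at least $k/2$.*

*Proof.* Lemma 2.3.4 gives $\mathbb E(r-1)^2\le0.02$. Hence $p:=\mathbb P\{Y\ne*\}=\mathbb E[r^2/(1+r^2)]\ge1/4$.

Given $Y=\pi$, the density of $I$ is $D=f(I\pi)^2/(p(1+r^2))$, and $\mathbb E\sqrt D\le2N^{-1/4}$. By Jensen's inequality,
$$\mathbb E[D\log D]\ge-2\log\mathbb E\sqrt D\ge\tfrac12\log N-\log4\ge2k .$$
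Multiply by $p$. ∎

We next condition on an initial segment of the tuple, in the spirit of the correlation rounding of Raghavendra and Tan (2012). For $0\le j\le K$, let $J=(I_1,\dots,I_j)$ and put
$$\xi_j(J,y):=\sqrt{\mathbb P\{Y=y\mid J\}},\qquad\beta_j:=\mathcal E(\xi_j).$$
For $i>j$, let $p_i^{J,y}$ be the distribution of $I_i$ given $J$ and $Y=y$. Let $q^J$ be the uniform distribution on the complement of $J$, and set $p_i^{J,y}:=q^J$ if $\xi_j(J,y)=0$.

Permuting the last $K-j$ entries of $I$ merely renames the labels. Consequently, the averages involving $p_i$ below do not depend on $i$. By Bayes' rule, $\xi_{j+1}((J,x),y)^2=\xi_j(J,y)^2\,p_{j+1}^{J,y}(x)/q^J(x)$. Taking inner products gives
$$\beta_{j+1}-\beta_j=\tfrac12\,\mathbb E\sum_y\xi_j(J,y)\,\xi_j(sJ,y)\,\Big\|s\sqrt{p_i^{J,y}}-\sqrt{p_i^{sJ,y}}\Big\|^2,\tag{3.2.3}$$
where $s$ permutes the coordinates of $\mathbb R^n$. In particular, $0=\beta_0\le\dots\le\beta_K\le\beta$.

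For $w\in\mathbb R^n$, write $w^\circ$ for the projection of $w$ orthogonal to the constants.

**Lemma 3.2.4.** *There is $j<K$ such that*
$$K-j\ge\frac k{8\log n},\qquad\beta_{j+1}-\beta_j\le\frac{8\beta\log n}k,\qquad\mathbb E\Big\|\Big(\sqrt{p_i^{J,Y}}\Big)^{\!\circ}\Big\|^2\ge h:=\frac c{\log n}.$$

*Proof.* Let $\delta_j$ be the expected relative entropy of $p_{j+1}^{J,Y}$ with respect to $q^J$. Then $\delta_j\le\log n$. By Lemma 3.2.2 and the chain rule, $\sum_{j<K}\delta_j\ge k/2$.

Each of the first two conditions fails for at most $k/(8\log n)$ indices, and these indices contribute at most $k/4$ in all. The indices with $\delta_j<1/8000$ contribute at most $k/8$. So some $j$ satisfies the first two conditions and has $\delta_j\ge1/8000$.

For $0\le t\le n$ we have $t\log t-t+1\le C(\log n)(\sqrt t-1)^2$. It follows that $\mathbb E\|\sqrt p-\sqrt q\|^2\ge c/\log n$, where $p=p_i^{J,Y}$ and $q=q^J$. Finally,
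$$\|(\sqrt p)^\circ\|^2\ge1-\langle\sqrt p,\sqrt q\rangle^2\ge\tfrac12\|\sqrt p-\sqrt q\|^2.\qquad∎$$

### 3.3. Colorings.

We now draw many labels for the same $J$ and use them to bias one coin at each position. The total bias will be so large that it remains visible after $J$ is forgotten.

*Proof of Proposition 3.1.2.* Take $j$ and $h$ from Lemma 3.2.4, and put $\theta^2:=h/100$. Let $L$ be the least positive integer for which $M:=L(K-j)$ satisfies
$$\theta^2Mh/4\ \ge\ Z_0:=8(K+3)\log n.$$
Then $M\le CK(\log n)^3\le n-j$ and $L\le C(\log n)^4$.

Given a uniform $J\in X_j$, let $\mathbf y=(y_1,\dots,y_L)$ consist of independent labels, each with distribution $\xi_j(J,\cdot)^2$. Put $\Xi(J,\mathbf y):=\prod_l\xi_j(J,y_l)$. Let $g=(g_{li})$ be independent fair signs, and define
$$w=w^{J,\mathbf y,g}:=\theta\sum_{l=1}^L\sum_{i=j+1}^Kg_{li}\sqrt{p_i^{J,y_l}},\qquad b_x:=\sin w_x .$$
Given all of this, let $\sigma\in\{\pm1\}^n$ have independent coordinates with means $b_x$. The probability of $\sigma$ is $\alpha(\sigma,w)^2$, where $\alpha(\sigma,w):=\prod_x\cos(\frac\pi4-\frac12\sigma_xw_x)$. Note that
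$$\sum_\sigma\alpha(\sigma,w)\alpha(\sigma,w')=\prod_x\cos\frac{w_x-w'_x}2\ \ge\ 1-\tfrac18\|w-w'\|^2.\tag{3.3.1}$$

Define
$$\Phi(\sigma;\mathbf y,g):=\Big(\mathbb E_J\big[\Xi(J,\mathbf y)^2\,\alpha(\sigma,w^{J,\mathbf y,g})^2\big]\Big)^{1/2}.$$
This is a unit vector for the norm that sums over $\sigma$ and $\mathbf y$ and averages over $g$. Let $S_n$ act on $\sigma$ alone, and let $\Phi_0$ be the invariant part of $\Phi$. By Lemma 2.2.2,
$$\gamma_{\rm rb}\|\Phi-\Phi_0\|^2\le\mathcal E(\Phi).\tag{3.3.2}$$

*The Dirichlet form is small.* Replace $J$ by $sJ$ in the formula for $\Phi(s\sigma;\mathbf y,g)$, and apply the Cauchy–Schwarz inequality and (3.3.1). This gives
$$1-\mathcal E(\Phi)\ \ge\ \mathbb E_{s,J,g}\sum_{\mathbf y}\Xi(J,\mathbf y)\,\Xi(sJ,\mathbf y)\Big(1-\tfrac18\big\|sw^{J,\mathbf y,g}-w^{sJ,\mathbf y,g}\big\|^2\Big).$$
The first term is $\mathbb E\langle\xi_j(J),\xi_j(sJ)\rangle^L\ge1-L\beta$. In the second, averaging over $g$ removes the cross terms and leaves $M$ squares. In each square, summing over the $L-1$ irrelevant labels gives a factor at most $1$. By (3.2.3) and Lemma 3.2.4,
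$$\mathcal E(\Phi)\le L\beta+\tfrac14\theta^2M(\beta_{j+1}-\beta_j)\le C\beta(\log n)^4.\tag{3.3.3}$$

*The bias is often large.* Put $A_x:=\sum_{l,i}p_i^{J,y_l}(x)$. The entries of a tuple are distinct, so $\sum_ip_i^{J,y}(x)\le1$. Given $J$, for $x\notin J$ the variable $A_x$ is therefore a sum of $L$ independent variables in $[0,1]$, with total mean $M/(n-j)\le1$. It vanishes for $x\in J$. Thus $\mathbb E\sum_xA_x^2\le2M$.

Since $|\sin t-t|\le t^2/2$ and $\mathbb E_gw_x^4\le3\theta^4A_x^2$, we obtain
$$\mathbb E\|b-w\|^2\le\tfrac32\theta^4M=0.015\,\theta^2Mh.$$
On the other hand, $\mathbb E\|w^\circ\|^2\ge\theta^2Mh$. Therefore $Z:=\|b^\circ\|^2$ has $\mathbb EZ\ge\theta^2Mh/2$. Also $\mathbb EZ^2\le\mathbb E\|w\|^4\le3\theta^4M^2$. The Paley–Zygmund inequality gives
$$\mathbb P\{Z\ge Z_0\}\ge h^2/48.$$

*The bias is visible without $J$.* For fixed $(\mathbf y,g)$, let $\mathcal A$ be the set of $\sigma$ such that, for some $J$, both $Z\ge Z_0$ and $\langle\sigma,b^\circ\rangle\ge Z/2$. In our experiment, $\langle\sigma,b^\circ\rangle$ has conditional mean $Z$ and conditional variance at most $Z$. By Chebyshev's inequality, $\|\Phi1_{\mathcal A}\|^2\ge h^2/96$.

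Suppose instead that the $\sigma_x$ are independent with any common mean. Then $\langle\sigma,b^\circ\rangle$ has mean zero. Hoeffding's inequality and a union bound over $J$ give $\mathbb P(\mathcal A)\le n^Ke^{-Z_0/8}=n^{-3}$. Each orbit of $S_n$ on $\{\pm1\}^n$ has probability at least $1/(n+1)$ for a suitable mean. So $\mathcal A$ has density at most $1/n$ in every orbit, and $\|\Phi_01_{\mathcal A}\|^2\le1/n$.

It follows that $\|\Phi-\Phi_0\|\ge h/20$. By (3.3.2) and (3.3.3),
$$\gamma_{\rm rb}\le C\beta(\log n)^6\le C\varepsilon(\log n)^7 .$$
Let $\varepsilon$ decrease to $\gamma(\lambda)$. ∎

### 3.4. Discarding Cards.

When $K$ is close to $n$, the union bound over $J$ is too costly. We then reduce the number of cards. The next lemma does so by playing a large dimension against a small rank, an idea related to that of Gowers (2008).

**Lemma 3.4.1.** *Let $8\le K\le n$, $m:=\lfloor K/8\rfloor$, and $K':=K-m$. Let $\xi$ be an equivariant function on $X_K$ with $\mathbb E\|\xi\|^2=1$, taking values in an irreducible representation of dimension $d$. Put $\kappa:=2^m\binom{n-K'}md^{-1/2}$.*

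(a) *If $\kappa\le1/8$, then $\gamma_{K'}\le4\mathcal E(\xi)$.*

(b) *If $d\ge(16n/K)^{4K}$, then $\gamma(K',d^{1/8})\le4\mathcal E(\xi)$.*

*Proof.* Let $S_m$ permute the last $m$ entries, and let $\Pi$ project onto its constituents of dimension at most $d^{1/4}$. The group $S_K$ contains eight conjugates of $S_m$ with disjoint supports. In any irreducible constituent for their product, at most three tensor factors have dimension greater than $d^{1/4}$. Hence $\operatorname{tr}\Pi\ge5d/8$.

By Schur's lemma, $\mathbb E\xi\xi^*=\mathrm{Id}/d$. For $J\in X_{K'}$, define
$$\eta(J):=\Big(\mathbb E\big[(\Pi\xi)(\Pi\xi)^*\ \big|\ (I_1,\dots,I_{K'})=J\big]\Big)^{1/2}.$$
This function is equivariant for the action of $S_{K'}$ on matrices by conjugation. It satisfies $\mathbb E\eta^2=\Pi/d$, so $\mathbb E\|\eta\|^2\ge5/8$. Apply Lemma 2.3.2 to the matrices with columns $\Pi\xi(I)$ and $\Pi\xi(sI)$, where $I$ runs over the extensions of $J$. This gives $\mathcal E(\eta)\le2\mathcal E(\xi)$.

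The extensions of $J$ by a given $m$-set form one $S_m$-orbit. The corresponding vectors $\Pi\xi(I)$ span a quotient of the regular representation of $S_m$ whose constituents have dimension at most $d^{1/4}$. There are at most $2^m$ partitions of $m$, so this span has dimension at most $2^md^{1/2}$. Thus $\eta(J)$ has rank at most $\kappa d$. For any matrix $Z$, the Cauchy–Schwarz inequality now gives
$$\mathbb E\langle Z,\eta\rangle^2\le\kappa d\;\mathbb E\|\eta Z\|^2\le\kappa\|Z\|^2.\tag{3.4.2}$$
In particular $\|\mathbb E\eta\|^2\le\kappa$, and (a) follows from (2.3.1).

For (b), let $\Pi'$ project the space of matrices onto its $S_{K'}$-constituents of dimension less than $d^{1/8}$. By the same orbit count, the matrices $\Pi'\eta(J)$ span a space of dimension at most $\binom n{K'}2^{K'}d^{1/4}$. Summing (3.4.2) over an orthonormal basis of this space gives
$$\mathbb E\|\Pi'\eta\|^2\le4^K\binom nKd^{-1/4}\le(e/4)^K\le\tfrac18.$$
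Now use (2.3.3). ∎

### 3.5. Breaking the Symmetry.

A slow eigenfunction may be nearly symmetric in its arguments, and then Lemma 3.4.1 does not apply to it. We show that a tensor power of order $\log n$ removes this symmetry. The idea of telling points apart by their relations to a tuple of other points is familiar from permutation groups; see Babai (1982).

Put $\gamma_*:=\min\{\gamma_{\rm rb},\gamma_{k_0}\}$. This is positive by Proposition 3.1.2.

**Lemma 3.5.1.** *There is a universal $c_0\in(0,1)$ with the following property. Suppose that $\lambda$ has depth $k$ with $k_0<k\le0.9n$, and that $\varepsilon:=\gamma(\lambda)\le c_0\gamma_*$. Then, for $K:=\lceil21k/20\rceil$,*
$$\gamma(K,n^{K/14})\le C\varepsilon\log n.$$

*Proof.* Take $f$ in a copy of $[\lambda]$ in $L^2(X_k)$, with $\mathbb Ef^2=1$ and $\mathcal E(f)=\varepsilon$. Form $u$ and $r$ as in Lemma 2.3.4. Since $[\lambda]$ does not occur in $L^2(X_{k-1})$, the average of $u(T,x)$ over $x\notin T$ vanishes for every $T\in X_{k-1}$.

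Put $\theta:=10^{-3}$ and $F:=(u,\theta)/\sqrt{r^2+\theta^2}$. Then $F$ is equivariant, $\|F\|=1$, and $\mathcal E(F)\le\varepsilon/\theta^2$. Moreover, $\|F-(u,0)\|\le|r-1|+2\theta$. For small $c_0$, Lemma 2.3.4 gives $\mathbb E\|F-(u,0)\|^2\le9\theta^2$.

By equivariance,
$$\phi_{xy}(T):=\langle F(T,x),F(T,y)\rangle$$
depends on $T$ only as a set. Since $\phi_{xx}=1\geq\phi_{xy}$, the mean over $T$ and distinct $x,y\notin T$ satisfies
$$\mathbb E\phi_{xy}(T)\le\mathbb E_T\|\mathbb E_xF(T,x)\|^2\le9\theta^2.\tag{3.5.2}$$
Lemma 2.4.1 applies to $\phi_{xy}$ with $t=k-1$, sets of size $K-2$, ground set of size $n-2$, and $\delta=1/25$.

*A Gram matrix.* For a $K$-set $S$, let $T$ be a uniform $(k-1)$-tuple in $S$. Define the $n\times n$ matrix
$$\Gamma_S(x,y):=\frac1K\,\mathbb E_T\big[\phi_{xy}(T)\,1\{x,y\in S\setminus T\}\big].$$
It is the Gram matrix of the functions $T\mapsto K^{-1/2}F(T,x)1\{x\in S\setminus T\}$, and its trace is at most $1$. For distinct $x,y\in S$,
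$$\Gamma_S(x,y)=\frac\omega K\,\bar\phi_{xy}(S\setminus\{x,y\}),\qquad\omega:=\frac{(K-k+1)(K-k)}{K(K-1)}\ge\frac1{441}.$$
Put $\tau:=n^{-1/4}$ and $B_S:=(\sqrt{\Gamma_S}-\tau)_+$. We claim that
$$\mathbb E\|B_S\|^2\le10\theta^2.\tag{3.5.3}$$

Regard $B$ as a vector in the representation $\bigoplus_j[n-j,j]\otimes\mathbb R^{n\times n}$, where $S_n$ moves $S$ and conjugates the matrix. Both parts of Lemma 2.3.2 together give $\mathcal E(B)\le2\mathcal E(F)$.

Let $S,S'$ be a uniform adjacent pair. The rows and columns of the two exchanged points contribute at most $4/K$ to $\|\Gamma_S-\Gamma_{S'}\|^2$. The other diagonal entries agree. By Lemma 2.4.1(a), the other off-diagonal entries contribute at most $C/K$ in expectation. The map $t\mapsto(\sqrt t-\tau)_+$ is $1/(2\tau)$-Lipschitz, so
$$\mathbb E\|B_S-B_{S'}\|^2\le C\sqrt n/K.$$
On the $j$th summand, $1-\mathbf B_K\ge j/K$. The components of $B$ with $j>n^{3/4}$ therefore have total squared norm at most $Cn^{-1/4}$. The remaining components have depth at most $n^{3/4}+2\le k_0$, by Lemma 2.2.1(b). If $B^0$ is the invariant part of $B$, it follows that
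$$\mathbb E\|B_S\|^2\le\mathbb E\|B^0_S\|^2+2c_0/\theta^2+Cn^{-1/4}.$$

Let $v_S:=1_S/\sqrt K$. The matrix $B^0_S$ is supported on $S\times S$ and commutes with all permutations of $S$. So it is a combination of $v_Sv_S^*$ and the identity on $S$, with coefficients independent of $S$. Since $B_S$ is positive semidefinite,
$$\mathbb E\|B^0_S\|^2\le(\mathbb E\,v_S^*B_Sv_S)^2+\frac{(\mathbb E\operatorname{tr}B_S)^2}{K-1}.$$
By (3.5.2), the first term is at most $\mathbb E\,v_S^*\Gamma_Sv_S\le9\theta^2+1/K$. The second is at most $\sqrt n/(K-1)$, because $\operatorname{tr}B_S\le\operatorname{tr}\Gamma_S/\tau$. This proves (3.5.3) when $c_0$ is small and $n$ is large.

*Most pairs can be told apart.* Write $\Gamma_S=\Gamma'+\Gamma''$, where $\Gamma'$ is the spectral part with eigenvalues greater than $4\tau^2$. Then
$$\operatorname{tr}\Gamma'\le4\|B_S\|^2,\qquad\|\Gamma''\|^2\le4n^{-1/2}.$$
By (3.5.3), at least half of all $S$ have $\operatorname{tr}\Gamma'\le80\theta^2$. Fix such an $S$. Call $x\in S$ *good* if $\Gamma'(x,x)\le160\theta^2/K$. The number $N$ of good points is at least $K/2$.

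For good $x,y$, positivity gives $|\Gamma'(x,y)|\le160\theta^2/K\le\omega/(4K)$. Also, $|\Gamma''(x,y)|\le\omega/(4K)$ for all but $CK^2n^{-1/2}$ pairs. Outside these pairs, distinct good points satisfy $\bar\phi_{xy}(S\setminus\{x,y\})\le1/2$. By Lemma 2.4.1(b),
$$\bar\phi_{xy}(S\setminus\{x,y,z\})\le3/4\tag{3.5.4}$$
for all but a fraction $Cn^{-1/2}$ of the triples of distinct good points.

*The tensor power.* For $I\in X_K$, let $U(I)$ be the function $\iota\mapsto F(I\iota)$ on the injections $\iota:\{1,\dots,k\}\to\{1,\dots,K\}$, with the uniform distribution on $\iota$. Then $U$ is equivariant, $\|U\|=1$, and $\mathcal E(U)=\mathcal E(F)$.

Suppose that $I$ has underlying set $S$ and that (3.5.4) holds. Let $\pi\in S_K$ be the 3-cycle for which $I\pi$ has $y,z,x$ where $I$ has $x,y,z$. With probability at least $c$, the tuple $I\iota$ contains $x$ but neither $y$ nor $z$. Given this event, the mean of $\langle F(I\iota),F(I\pi\iota)\rangle$ is the left side of (3.5.4). Hence $\langle U(I),U(I\pi)\rangle\le1-c$.

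Let $\ell:=\lceil C\log n\rceil$ with $C$ sufficiently large, and put
$$\xi(I):=\big((1,U(I))/\sqrt2\big)^{\otimes\ell}.$$
Then $\xi$ is equivariant, $\|\xi\|=1$, and $\mathcal E(\xi)\le\ell\,\mathcal E(F)\le C\varepsilon\log n$. For each 3-cycle just considered, $\langle\xi(I),\pi\xi(I)\rangle\le1/n$.

Decompose $\xi(I)$ under the subgroup $S_N\le S_K$ that permutes the places of the good points. The average of $\langle\xi(I),\pi\xi(I)\rangle$ over its 3-cycles is at most $Cn^{-1/2}$. By Lemma 2.2.1(c) and Markov's inequality, at least half of $\|\xi(I)\|^2$ lies on partitions $\nu$ with
$$\sum_{(i,j)\in\nu}(j-i)^2\le CN^3n^{-1/2}.$$
The rows and columns of such a $\nu$, and therefore its hooks, have length at most $CNn^{-1/6}$. By the hook formula,
$$d_\nu\ge\frac{N!}{(CNn^{-1/6})^N}\ge n^{N/7}\ge n^{K/14}.$$
Such a $\nu$ can occur only inside an $S_K$-constituent of at least this dimension. Averaging over $I$ and applying (2.3.3) with $a=1/4$ completes the proof. ∎

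### 3.6. Analysis of the Full Deck.

*Proof of Theorem 3.1.1.* Let $\lambda$, $k$, and $K$ be as in Lemma 3.5.1. We apply that lemma once and then Lemma 3.4.1(b) a total of $t:=\lfloor\frac14\log\log n\rfloor$ times. Put
$$K_0:=K,\qquad K_{i+1}:=K_i-\lfloor K_i/8\rfloor,\qquad\log D_i:=8^{-i}K(\log n)/14.$$
For $i\le t$ we have $K_i\ge n/(\log n)^5$ and $\log D_i\ge K(\log n)^{0.47}/14$. So $D_i\ge(16n/K_i)^{4K_i}$, and
$$\gamma_{K_t}\le\gamma(K_t,D_t)\le4^t\gamma(K_0,D_0)\le\gamma(\lambda)(\log n)^2.$$
Moreover, $K_t\le0.88^tK\le k(\log n)^{-1/40}$.

A nontrivial partition of depth at most $0.9n$ to which Lemma 3.5.1 does not apply has $\gamma(\lambda)\ge c_0\gamma_*$. Thus, for $k_0<x\le0.9n$,
$$\gamma_x\ \ge\ \min\Big\{c_0\gamma_*,\ \frac{\gamma_{x(\log n)^{-1/40}}}{(\log n)^2}\Big\}.$$
After at most 160 iterations the subscript is at most $k_0$. By Proposition 3.1.2,
$$\gamma_{0.9n}\ge c\,\gamma_{\rm rb}/(\log n)^{327}.\tag{3.6.1}$$

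It remains to treat $\lambda$ with $\lambda_1<0.1n$ and $d_\lambda>1$. Let $v\in[\lambda]$ be a unit vector with $\mathcal E(v)=\gamma(\lambda)$, and let $\lambda'$ be the conjugate partition.

Suppose first that $\lambda_1'\ge0.6n$. The vector $v\otimes v$ lies in $[\lambda]\otimes[\lambda]\cong[\lambda']\otimes[\lambda']$, whose constituents have depth at most $0.8n$. Its invariant part has squared norm $1/d_\lambda\le1/2$, and $\mathcal E(v\otimes v)\le2\gamma(\lambda)$. Hence $\gamma_{0.9n}\le4\gamma(\lambda)$.

Suppose instead that $\lambda_1'<0.6n$. A box $(i,j)$ with $i,j\ge2$ has $i+j-1\le ij/2+1\le n/2+1$. So the diagram has at most $0.6n$ nonempty antidiagonals, of sizes $m_1,m_2,\dots$, say. Filling them one after another, each in any order, always gives a standard tableau. Therefore
$$d_\lambda\ge\prod_im_i!\ge\prod_i2^{m_i-1}\ge2^{0.4n}.$$
Apply Lemma 3.4.1(a) with $K=n$ to the function $\xi(I):=I^{-1}v$ on $X_n=S_n$. Here $\mathcal E(\xi)=\gamma(\lambda)$ and $\kappa\le2^{n/8-n/5}\le1/8$. Again $\gamma_{0.9n}\le4\gamma(\lambda)$.

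Thus $\gamma\ge\gamma_{0.9n}/4$, and (3.6.1) completes the proof. ∎

## 4. Random Walks on Wreath Products.

### 4.1. Introduction.

Now let each card carry an orientation in a finite abelian group $G$. A step permutes the cards and changes any number of orientations, according to an arbitrary probability measure $Q$ on $W:=G\wr S_n$. The cases $G=\mathbb Z_2$ and $G=\mathbb Z_m$ are the flipped cards and the spinning wheels of Schoolfield (2002).

Let $\gamma_W$ be the spectral gap of this walk, and let $\gamma_{\rm rb}$ refer to the image $P$ of $Q$ in $S_n$. Let $\gamma_{\rm or}$ be the gap of the walk on $W/A_n$. This chain records the orientation showing at each position and the parity of the permutation, but not the identity of any card.

**Theorem 4.1.1.** *There are universal constants $b$ and $n_0$ such that, for every abelian $G$, every $n>\max\{n_0,2|G|\}$, and every probability measure $Q$ on $G\wr S_n$,*
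$$\frac{\min\{\gamma_{\rm rb},\gamma_{\rm or}\}}{(\log n)^b}\ \le\ \gamma_W\ \le\ \min\{\gamma_{\rm rb},\gamma_{\rm or}\}.$$

Alon, Lubotzky and Wigderson (2001) related expansion in a semidirect product to expansion in its two factors, for generators adapted to the product. Here $Q$ is arbitrary, and the new input is Theorem 3.1.1.

### 4.2. Analysis of the Oriented Deck.

*Proof of Theorem 4.1.1.* The upper bound is immediate. Let $\gamma_S$ be the gap of $P$ on $S_n$. The sign representation occurs in $L^2(W/A_n)$, so $\gamma_S\ge\min\{\gamma,\gamma_{\rm or}\}$. By Theorem 3.1.1, it suffices to prove $\gamma_W\ge c\min\{\gamma_S,\gamma_{\rm or}\}$. We may assume $\gamma_S>0$.

Consider the complex mean-zero eigenfunctions on $W$ with eigenvalue $\gamma_W$. They form a space that is stable under right translation. So for some character $\chi=(\chi_1,\dots,\chi_n)$ of $G^n$, it contains a nonzero function with $f(wx)=\chi(x)f(w)$ for all $x\in G^n$.

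Divide $\{1,\dots,n\}$ into blocks according to the value of $\chi_i$, and let $H\le S_n$ be the group preserving each block. It acts by right translation on the eigenfunctions of this form. Choose an irreducible subspace, with orthonormal basis $f_1,\dots,f_d$, and put $f:=d^{-1/2}(f_1,\dots,f_d)$.

Suppose that $d\ge2$. Then $\Psi:=\sqrt{ff^*}$ is a function on $W/G^n=S_n$ with $\mathbb E\|\Psi\|^2=1$. By Lemma 2.3.2, $\mathcal E(\Psi)\le2\gamma_W$. By Schur's lemma, $\mathbb E\Psi$ is a scalar matrix, and its trace is at most $1$. Thus $\|\mathbb E\Psi\|^2\le1/d$, and $\gamma_S\le4\gamma_W$.

Now suppose that $d=1$. The symmetric group of each block then acts on $f$ either trivially or by the sign. If all blocks of size at least $2$ act in the same way, then $H\cap A_n$ fixes $f$. Translates of $f$ by permutations outside $H$ are orthogonal to $f$. So the average of its right translates over $A_n$ is nonzero, and $\gamma_W\ge\gamma_{\rm or}$.

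In the remaining case, take a largest block. It has at least three elements because $n>2|G|$. Take also a block of size at least $2$ that acts in the other way. Number the indices so that $1,2$ lie in the latter block and $3,4,5$ in the former.

Put $z:=f/\max\{1,|f|\}$. For distinct $i,j\le5$, define $z_{ij}(w):=z(w\pi)$, where $\pi\in A_5$ sends $1$ to $i$ and $2$ to $j$. This does not depend on the choice of $\pi$. Since $(1\,2)(3\,4)$ acts on $f$ by $-1$, we have $z_{ji}=-z_{ij}$. For distinct indices, put
$$F_{ijkl}:=z_{ik}\,\overline{z_{il}}\,\overline{z_{jk}}\,z_{jl}.$$
The characters of $G^n$ cancel in this product, so $F_{ijkl}$ is a function on $S_n$. Right translation by $\sigma\in S_5$ sends each $z_{ij}$ to $\pm z_{\sigma(i)\sigma(j)}$, with a sign depending only on $\sigma$. Hence all the $F_{ijkl}$ have the same mean $\kappa$.

Write $\delta:=\gamma_W/\gamma_S$. Since $\mathcal E(F_{ijkl})\le16\gamma_W$, and since $|f|$ is also a function on $S_n$,
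$$\mathbb E|F_{ijkl}-\kappa|^2\le16\delta,\qquad\mathbb E(1-|z_{ij}|)^2\le2\delta.$$
Direct multiplication gives
$$F_{1234}F_{1245}F_{1253}=\prod_{i\le2<j\le5}|z_{ij}|^2,\qquad F_{1234}F_{1342}F_{1423}=-\prod_{i<j\le4}|z_{ij}|^2.$$
Taking expectations, we find that both $|\kappa^3-1|$ and $|\kappa^3+1|$ are at most $C\sqrt\delta$. Therefore $\delta\ge c$. ∎

For symmetric $Q$, let $Q_t$ be the distribution of the continuous-time walk, and let $U$ be uniform on $W$. Theorem 4.1.1 and the spectral decomposition give
$$\|Q_t-U\|_{\rm TV}\le\tfrac12|W|^{1/2}\|Q_t-U\|_2\le\tfrac12e^{-u}\quad\text{when}\quad t\ge\frac{(\log n)^b\,(\tfrac12\log|W|+u)}{\min\{\gamma_{\rm rb},\gamma_{\rm or}\}}.$$
If $Q$ has bounded support and the two gaps are bounded below, this is within a power of $\log n$ of the counting lower bound.

The table lists the comparisons obtained. In each row, the gap in the first column is at least the gap in the second divided by the stated loss.

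| Chain | Compared with | Loss | Proof |
|---|---|---|---|
| $k\le n/(\log n)^4$ distinct cards | colors | $C(\log n)^7$ | Prop. 3.1.2 |
| $S_n$, apart from parity | colors | $(\log n)^{a}$ | Thm. 3.1.1 |
| $G\wr S_n$, $G$ abelian | the slower of $S_n$ and orientations with parity | $C$ | pf. of Thm. 4.1.1 |
| $G\wr S_n$, $G$ abelian | the slower of colors and orientations with parity | $(\log n)^{b}$ | Thm. 4.1.1 |

The conjecture of Kozma and Puder would imply that the powers of $\log n$ can be replaced by constants. We have not been able to remove them. We have also not proved a corresponding comparison of mixing times for general walks.

## References.

Alon, N., Lubotzky, A. and Wigderson, A. (2001). Semi-direct product in groups and zig-zag product in graphs: connections and applications. *Proc. 42nd FOCS*.

Araki, H. and Yamagami, S. (1981). An inequality for Hilbert–Schmidt norm. *Comm. Math. Phys.* **81**.

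Arora, S., Barak, B. and Steurer, D. (2015). Subexponential algorithms for unique games and related problems. *J. ACM* **62**.

Assaf, S., Diaconis, P. and Soundararajan, K. (2011). A rule of thumb for riffle shuffling. *Ann. Appl. Probab.* **21**.

Babai, L. (1982). On the order of doubly transitive permutation groups. *Invent. Math.* **65**.

Beaumont, R. A. and Peterson, R. P. (1955). Set-transitive permutation groups. *Canad. J. Math.* **7**.

Caputo, P., Liggett, T. M. and Richthammer, T. (2010). Proof of Aldous' spectral gap conjecture. *J. Amer. Math. Soc.* **23**.

Cesi, F. (2020). On the spectral gap of some Cayley graphs on the Weyl group $W(B_n)$. *Linear Algebra Appl.* **586**.

Diaconis, P. and Saloff-Coste, L. (1993). Comparison techniques for random walk on finite groups. *Ann. Probab.* **21**.

Diaconis, P. and Shahshahani, M. (1981). Generating a random permutation with random transpositions. *Z. Wahrsch. Verw. Gebiete* **57**.

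Diaconis, P. and Shahshahani, M. (1987). Time to reach stationarity in the Bernoulli–Laplace diffusion model. *SIAM J. Math. Anal.* **18**.

Gowers, W. T. (2008). Quasirandom groups. *Combin. Probab. Comput.* **17**.

Helfgott, H. A. and Seress, Á. (2014). On the diameter of permutation groups. *Ann. of Math.* **179**.

Ingram, R. E. (1950). Some characters of the symmetric group. *Proc. Amer. Math. Soc.* **1**.

James, G. and Kerber, A. (1981). *The Representation Theory of the Symmetric Group.* Addison-Wesley.

Levhari, N. and Puder, D. (2026). Aldous-type spectral gaps in generalized symmetric groups. arXiv:2605.22101.

Livingstone, D. and Wagner, A. (1965). Transitivity of finite permutation groups on unordered sets. *Math. Z.* **90**.

Parzanchevski, O. and Puder, D. (2020). Aldous' spectral gap conjecture for normal sets. *Trans. Amer. Math. Soc.* **373**.

Raghavendra, P. and Tan, N. (2012). Approximating CSPs with global cardinality constraints using SDP hierarchies. *Proc. 23rd SODA*.

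Schoolfield, C. H., Jr. (2002). Random walks on wreath products of groups. *J. Theoret. Probab.* **15**.

Zhu, H. (2026). Random walks on wreath products and spectral gaps for coloured interchange processes. arXiv:2608.20613.
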